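\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\eps{\epsilon}
\newcommand\vt{\vartheta}

\begin{document}

\title{An h-principle for proper minimal submanifolds of Euclidean spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every immersion of an open manifold of dimension $n\ge3$, orientable or not, into $\R^N$ with $N\ge n+3$ is regularly homotopic to a proper minimal immersion, with approximation on Runge compact sets (Theorem \ref{main}). In particular, every open $n$-manifold is diffeomorphic to a properly embedded minimal submanifold of $\R^{2n+1}$. In codimension two we obtain complete minimal immersions in every regular homotopy class. The complex analytic methods used for surfaces are replaced by the gluing of many thin copies of one minimal submanifold with screw motion symmetry.
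\end{abstract}

\maketitle

\section{Introduction}

\subsection{A summary of the main results}
An immersion into $\R^N$ is \emph{minimal} if its mean curvature vector vanishes. Its components are then harmonic, so its domain cannot be a closed manifold. A basic question of the global theory is whether the topology of a proper minimal submanifold is restricted in any other way.

For surfaces it is not. Ferrer, Mart\'in and Meeks \cite{FMM} realized arbitrary topological types in $\R^3$, and Alarc\'on and L\'opez \cite{AL1,AL2} arbitrary conformal types. Alarc\'on, Forstneri\v c and L\'opez proved Runge theorems in every codimension and embedded every open surface properly and minimally in $\R^5$. See \cite{AFL1} for the orientable case and \cite[Theorem 1.6]{AFL2}, the starting point of this paper, for the non-orientable one. For h-principles and families of minimal surfaces, see \cite{FL,AF2}.

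These results rest on the Weierstrass representation, which is not available in dimensions $n\ge3$. There the known examples come from calibrations, from symmetry, or from gluing catenoids \cite{FP,AM}, and they have special topology. Recent work obtains restrictions under hypotheses on growth or total curvature \cite{CM,DZ}. We show that without such hypotheses, and in codimension at least three, the only restrictions are those of smooth immersion theory.

A manifold is \emph{open} if it is connected, noncompact and without boundary. A compact set $K\subset M$ is \emph{Runge} if $M\setminus K$ has no relatively compact component.

\begin{theorem}[The h-principle with approximation]\label{main}
Let $M$ be an open manifold of dimension $n\ge3$, let $K\subset M$ be a compact Runge set (possibly empty), and let $X\colon M\to\R^N$ be a smooth immersion which is minimal near $K$.
\begin{enumerate}
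\item[(i)] If $N\ge n+3$, then $X$ is regularly homotopic to a proper minimal immersion $\widetilde X\colon M\to\R^N$ which is as close as desired to $X$ in $C^r(K)$, for any given $r$.
\item[(ii)] If $N\ge2n+1$, then $\widetilde X$ can be chosen to be an embedding.
\item[(iii)] If $N=n+2$, then {\rm (i)} holds with ``complete'' in place of ``proper''.
\end{enumerate}
\end{theorem}

Together with the immersion theorems of Whitney and Hirsch \cite{Hi}, this gives the following.

\begin{corollary}
Let $M$ be an open manifold of dimension $n\ge3$. Then $M$ is diffeomorphic to a properly embedded minimal submanifold of $\R^{2n+1}$. For $N\ge n+3$, it admits a proper minimal immersion into $\R^N$ if and only if $TM$ is a direct summand of the trivial bundle of rank $N$.
\end{corollary}

For example, every contractible open $n$-manifold admits a proper minimal immersion into $\R^{n+3}$. Thus every exotic $\R^4$ is a proper minimal submanifold of $\R^7$, and a properly embedded one in $\R^9$. We do not settle the case of hypersurfaces, nor properness in codimension two.

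\subsection{The method}
We argue by induction over an exhaustion of $M$. The difficulty is to push the boundary of a compact minimal piece far away without changing its topology. For surfaces this can be done by the Riemann--Hilbert method \cite{AF1,ADFL,AFL2}, in which the boundary is made to spin rapidly. That method suggested our construction.

A soft argument makes the immersion minimal outside finitely many solid cylinders. In these we drill many thin parallel holes and continue the submanifold through each hole by a small copy of one model, the \emph{twisted tube}. This model has codimension two for every $n$. It is flat at one end and opens into an infinitely covered cone over $S^{n-2}\times S^1$ at the other. The cones carry the unwanted mean curvature to a distant boundary. The key fact is Lemma \ref{positive}, which confines the instability of the model to a few low modes. A third normal direction is needed only to keep the cones away from the origin.

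The reduction to an ordinary differential equation follows Hsiang and Lawson \cite{HL}, and the limiting equation on the cone is of the type studied in \cite{BDG,Al}. We also use Agmon's weighted estimates \cite{Ag} and a corrector of the kind familiar from perforated domains \cite{CiM}.

\section{Preliminaries}

Throughout, $m=n-1\ge2$ and $\alpha\in(0,1)$ is fixed. A \emph{domain} is a compact smoothly bounded submanifold $L$ of codimension zero, with boundary $bL$ and interior $\mathring L$.

\subsection{The Jacobi operator}
Let $X$ be an immersion with second fundamental form $A$ and mean curvature vector $H(X)$, and let $v$ be a normal section which is small in $C^1$. Then $X+v$ is minimal if and only if the projection of $H(X+v)$ to the normal bundle of $X$ vanishes. This projection equals
\begin{equation}\label{expand}
H(X)+Jv+Q(v),\qquad Jv=\Delta^\perp v+\sum_{i,j}\langle A_{ij},v\rangle A_{ij},
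\end{equation}
where $Q$ depends smoothly on the $2$-jet of $v$ and vanishes to second order at $v=0$. By elliptic regularity, small $C^{2,\alpha}$ solutions are smooth. Where $H(X)=0$, they are also small in every $C^r$ norm on compact sets. The operator $J$ is formally self-adjoint with scalar principal part, so it has the unique continuation property \cite{Ar}.

\begin{lemma}\label{inverse}
If $M$ is open and $\Omega\Subset M$, then $J$ has a bounded right inverse $G\colon L^2(\Omega)\to L^2(\Omega)$.
\end{lemma}

\begin{proof}
By duality it suffices to show that $\|\psi\|\le C\|J\psi\|$ for smooth $\psi$ with compact support in $\Omega$. If this failed, elliptic estimates and Rellich's theorem would give a nonzero compactly supported solution of $J\psi=0$ on $M$, contradicting unique continuation.
\end{proof}

\subsection{Approximation on thin sets}
The next lemma uses a scheme familiar from \cite{Gr}: solve to infinite order along a thin set, then apply the implicit function theorem.

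\begin{lemma}\label{thin}
Let $X\colon M\to\R^N$ be an immersion of an open manifold which is minimal near a compact set $S$. Let $Z$ be a finite union of compact subsets of smooth hypersurfaces. Then $X$ can be approximated in $C^1(M)$ and in $C^r(S)$ by immersions which are minimal near $S\cup Z$ and equal $X$ outside a compact set.
\end{lemma}

\begin{proof}
Adding one piece at a time, we may assume that $Z\subset\{x=0\}$ in coordinates $(x,y)$. If $c_k(y)$ is normal to $X$ at $(0,y)$ and $k\ge2$, then adding $x^kc_k(y)$ to $X$ changes the mean curvature by $k(k-1)g^{xx}x^{k-2}c_k+O(x^{k-1})$. So we can choose $c_2,c_3,\dots$ successively to make it vanish to infinite order along $x=0$. The $c_k$ vanish on a fixed neighborhood of $S$. After cutting off in $y$, Borel's lemma gives a $C^1$-small perturbation $X_1$, equal to $X$ near $S$, whose mean curvature $H$ vanishes to infinite order on $S\cup Z$.

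Choose cutoffs $\chi_\delta$, equal to $1$ near $S\cup Z$ and supported in its $\delta$-neighborhood, with $|\nabla^j\chi_\delta|\le C_j\delta^{-j}$. Then $\chi_\delta H\to0$ in $C^\infty$. Fix $\Omega\Subset M$ and $\zeta\in C_c^\infty(\Omega)$ with $\zeta=1$ near $S\cup Z$, and take $G$ from Lemma \ref{inverse} for $X_1$. By interior estimates and the contraction principle, the equation
\[
h=-\chi_\delta H-\zeta Q(Gh)
\]
has a solution tending to $0$ in $C^{r,\alpha}$ as $\delta\to0$. By \eqref{expand}, $X_1+\zeta Gh$ is minimal where $\chi_\delta=1$.
\end{proof}

\subsection{Smooth immersions}
We use two standard facts from Smale--Hirsch theory \cite{Hi,Gr}. Let $X\colon M\to\R^N$ be an immersion with $N>n$, and let $S\subset M$ be compact.
\begin{enumerate}
\item[(SH1)] Every regular homotopy of $X$ defined near $S$ agrees near $S$ with a regular homotopy of $X$ on all of $M$.
\item[(SH2)] If $F\colon M\to\R^N$ is continuous and equals $X$ near $S$, then $X$ is regularly homotopic, relative to $S$, to immersions arbitrarily close to $F$ in the fine $C^0$ topology.
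\end{enumerate}

\section{Twisted tubes}

\subsection{The model}
On $\mathcal T=\R\times S^{m-1}\times\R$ consider the map
\[
Y(t,\omega,s)=\bigl(\sigma(t)\omega,\ s,\ \rho(t)e^{is}\bigr)\in\R^m\times\R\times\C\subset\R^N,
\]
where $\sigma'=\cos\vt$ and $\rho'=\sin\vt$. Put $f=\sqrt{1+\rho^2}$ and $W=\sigma^{m-1}f$. The induced metric is $g_Y=dt^2+\sigma^2d\omega^2+f^2ds^2$, and $Y$ is minimal if and only if
\begin{equation}\label{ode}
\vt'=\frac{\rho}{f^2}\cos\vt-\frac{m-1}{\sigma}\sin\vt .
\end{equation}
This equation gives
\begin{equation}\label{laws}
(W\sin\vt)'=\frac{W\rho}{f^2},\qquad (f\cos\vt)'=\frac{(m-1)f\sin^2\vt}{\sigma}.
\end{equation}

\begin{lemma}\label{model}
For every large $a$ there is a solution on $\R$ with $\sigma,\rho>0$, $0<\vt<\pi$ and $\sigma(0)=a$ which has the following properties.
\begin{enumerate}
\item[(a)] For $t\le0$ it is a graph $\rho=\rho(\sigma)$ over $[a,\infty)$ of small slope, and $\rho$ and all its derivatives are $O(e^{-\sigma/2})$.
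\item[(b)] As $t\to+\infty$ we have $\rho\to\infty$. Both $\sigma/\rho$ and $\cot\vt$ equal $\sqrt{m-1}+O(\rho^{-c})$ for some $c>0$, and their derivatives in $\log\rho$ are $O(\rho^{-c})$.
\item[(c)] We have $\sigma\ge a/2$ where $\rho\le a^{3/4}$, and $\cos\vt>0$ where $\rho\ge a^{2/3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a graph, \eqref{ode} reads
\[
\rho_{\sigma\sigma}=(1+\rho_\sigma^2)\Bigl(\frac{\rho}{f^2}-\frac{m-1}\sigma\rho_\sigma\Bigr).
\]
This is a small perturbation of $\rho_{\sigma\sigma}=\rho$. Fix a small $\rho_0>0$. For all large $a$, the contraction principle gives a solution with $\rho(a)=\rho_0$ and $|\rho|+|\rho_\sigma|\le C\rho_0e^{(a-\sigma)/2}$. The maximum principle gives $\rho>0$ and $\rho_\sigma<0$. Traversing the graph with $\sigma$ decreasing, we get (a).

To continue the solution, put $y=\sigma/\rho$, $z=\cot\vt$ and $c_0=\sqrt{m-1}$, and let a dot denote $d/d\log\rho$. Then
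\[
\dot y=z-y,\qquad \dot z=(1+z^2)\Bigl(\frac{c_0^2}{y}-z+\frac z{f^2}\Bigr).
\]
The function
\[
V=\int_{c_0}^z\frac{x-c_0}{1+x^2}\,dx+\int_{c_0}^y\Bigl(c_0-\frac{c_0^2}x\Bigr)dx
\]
is proper on $\{y>0\}$ and satisfies
\[
\dot V=-\frac{\rho^2}{f^2}(z-c_0)^2-\frac{c_0}y(y-c_0)^2+\frac{c_0(z-c_0)}{f^2}.
\]
Hence $\dot V\le C\rho^{-4}$ for $\rho\ge\rho_0$. So the solution exists for all $\rho\ge\rho_0$, and $(y,z)$ stays in a compact set. On that set $\dot V\le C\rho^{-4}-cV$, which gives (b).

By \eqref{laws}, $f\cos\vt$ increases from $-1$, and $\cos\vt=-1/f+O(\rho/a)$ as long as $\sigma\ge a/2$. For $\rho_0\le\rho\le a^{3/4}$ this bounds $\sin\vt$ below independently of $a$, and so $|\sigma-a|\le Ca^{3/4}$ there. Then \eqref{laws} gives $f\cos\vt\ge-1+c(\rho^2-\rho_0^2)/a$ in this range. Monotonicity of $f\cos\vt$ completes the proof of (c).
\end{proof}

We call $\{t\le0\}$ the \emph{flat end} and $\{t\ge0\}$ the \emph{conical end}.

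\subsection{The second variation}
The normal bundle of $Y$ has the orthonormal frame
\[
\mu=(-\sin\vt\,\omega,\,0,\,\cos\vt\,e^{is}),\qquad \nu=f^{-1}(0,\,-\rho,\,ie^{is}),
\]
completed by constant vectors. The only nonzero normal derivatives are $\nabla_s\mu=\kappa\nu$ and $\nabla_s\nu=-\kappa\mu$, where $\kappa=f^{-1}\cos\vt$. The zero order part of $J$ is diagonal, with entries
\[
a_\mu=\frac{(m-1)\sin^2\vt}{\sigma^2}+\frac{\rho^2\cos^2\vt}{f^4}+\vt'^2,\qquad a_\nu=\frac{2\sin^2\vt}{f^4},
\]
and $0$ in the constant directions.

Normal sections decompose into modes $v=(p\mu+iq\nu+z)\Theta(\omega)e^{i\xi s}$. Here $p,q,z$ depend on $t$, $z$ lies in the constant directions, and $\Theta$ is a spherical harmonic of degree $k$ and eigenvalue $\lambda_k=k(k+m-2)$. The form $-\int\langle Jv,v\rangle$ reduces to a form $I_{k,\xi}$ with real coefficients. On real pairs $(p,q)$ it equals
\[
\int\Bigl[p'^2+q'^2+\Bigl(\frac{\lambda_k}{\sigma^2}+\frac{\xi^2+\kappa^2}{f^2}\Bigr)(p^2+q^2)-a_\mu p^2-a_\nu q^2-\frac{4\xi\kappa}{f^2}pq\Bigr]W\,dt .
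\]
Put $\xi_1=\sqrt{1+1/m}$ and fix $\xi_0\in(1,\xi_1)$.

\begin{lemma}\label{positive}
If $a$ is large enough, the following hold for compactly supported modes.
\begin{enumerate}
\item[(a)] If $k\ge2$, then $I_{k,\xi}(v)\ge(m+1)\int|v|^2\sigma^{-2}W\,dt$ for all $\xi$.
\item[(b)] If $k\le1$ and $|\xi|\ge\xi_0$, then $I_{k,\xi}(v)\ge c\,\xi^2\int|v|^2f^{-2}W\,dt$ with $c>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both claims are clear for the component $z$, so let $z=0$. Translations of the three factors of $\R^m\times\R\times\C$ give the Jacobi fields
\[
(p,q;k,\xi)=(\sin\vt,0;1,0),\qquad(0,\rho/f;0,0),\qquad(\cos\vt,1/f;0,1).
\]
Substitute $p=\hat p\sin\vt$ and $q=\hat q\rho/f$. Using the first two Jacobi fields we get
\begin{multline*}
I_{k,\xi}=\int\Bigl[\hat p'^2\sin^2\vt+\frac{\rho^2}{f^2}\hat q'^2+\frac{\xi^2}{f^2}(p^2+q^2)\\
+\frac{\lambda_k-m+1}{\sigma^2}p^2+\frac{\lambda_k}{\sigma^2}q^2\Bigr]W\,dt-2\xi\int\Gamma_1'\,\hat p\hat q\,dt,
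\end{multline*}
where $\Gamma_1(t)=\int_{-\infty}^t2W\rho f^{-4}\sin\vt\cos\vt$. Let $\Gamma=W\rho f^{-2}\sin\vt$. By \eqref{laws},
\[
\Gamma'=Wf^{-4}(\sin^2\vt+\rho^2\cos^2\vt)\ge|\Gamma_1'|,
\]
and hence $|\Gamma_1|\le\Gamma$. After an integration by parts, the last term of $I_{k,\xi}$ is at most
\[
2|\xi|\int\Bigl(|\hat p'\sin\vt|\,\frac{|q|}f+\Bigl|\frac\rho f\hat q'\Bigr|\,\frac{|p|}f\Bigr)W\,dt
\]
in absolute value. This is dominated by the first three terms, so
\begin{equation}\label{key}
I_{k,\xi}\ge\int\frac{\lambda_k-m+1}{\sigma^2}(p^2+q^2)\,W\,dt\qquad\text{for all }k,\xi.
\end{equation}
Since $\lambda_2=2m$, this proves (a).

For $\pm\xi\ge1$, the bound $|\kappa|\le1$ gives
\begin{equation}\label{shift}
I_{k,\xi}\ge I_{k,\pm1}+(|\xi|-1)^2\int(p^2+q^2)f^{-2}W\,dt.
\end{equation}
With \eqref{key}, this proves (b) for $k=1$. It also proves (b) for $k=0$ when $v$ is supported in $\{\rho\le a^{3/4}\}$, because $f^2/\sigma^2\le Ca^{-1/2}$ there.

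On $\{\rho\ge a^{2/3}\}$ we have $\cos\vt>0$. By the third Jacobi field, $p=\cos\vt$ solves
\[
-W^{-1}(Wp')'+\Bigl(\frac{1+\kappa^2}{f^2}-\frac2{f^4}-a_\mu\Bigr)p=0 .
\]
Use this positive solution for $p$, and $\rho/f$ for $q$. For $v$ supported in this region we obtain
\[
I_{0,\xi}\ge\int\bigl(\xi^2-1-2|\xi|/f\bigr)(p^2+q^2)f^{-2}W\,dt,
\]
which again gives (b). In both regions $c$ is independent of large $a$.

Finally, take $\chi_1^2+\chi_2^2=1$ subordinate to the two regions, with $|\chi_j'|\le C/(f\log a)$. The identity
\[
I(v)=I(\chi_1v)+I(\chi_2v)-\int(\chi_1'^2+\chi_2'^2)|v|^2W\,dt
\]
completes the proof.
\end{proof}

We now fix such an $a$.

\subsection{Solving the Jacobi equation}
The metric $f^{-2}g_Y$ has bounded geometry. Let $|v|_j$ be the function on $\mathcal T$ given by the $C^{j,\alpha}$ norm of $v$ on unit balls of this metric. Put $P=f^2J$ and $\lambda(b)=b(b+m-1)$. Since $\lambda(1)=m$ and $\lambda(2)=2m+2$, there is $\beta_0\in(1,2)$ with $\lambda(\beta_0)=2m+1$. Fix exponents
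\begin{equation}\label{exponents}
\beta_0<\beta<\beta'<1+\beta/2<2 .
\end{equation}

\begin{proposition}\label{solver}
Let $t_0<0$. If $h$ is supported in $\{t\ge t_0\}$ and $|h|_0\le f^\beta$, then $Pv=h$ has a solution, depending linearly on $h$, with
\[
|v|_2\le C\sigma^{-m}\quad(t\le0),\qquad |v|_2\le Cf^{\beta'}\quad(t\ge0).
\]
\end{proposition}

\begin{proof}
By Schauder estimates it suffices to bound local $L^2$ norms. We use the following remark on Fourier multipliers in $s$. Suppose that $G(\xi)$ are operators between Hilbert spaces, and that $G$, $\partial_\xi G$ and $\partial_\xi^2G$ are uniformly bounded. If $h$ is supported in $|s-j|\le1$, then $\|(1+(s-j)^2)Gh\|_{L^2}\le C\|h\|_{L^2}$. Summing over $j\in\mathbb Z$ shows that $G$ acts boundedly on functions whose $L^2$ norms over unit intervals are bounded.

\emph{Step 1: reduction to decaying data.} Put $\tau=\log\rho$. On the conical end, $mP$ differs by terms with coefficients $O(\rho^{-c})$ from
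\[
P_\infty=\partial_\tau^2+(m-1)\partial_\tau+\tfrac m{m-1}\Delta_\omega+m\partial_s^2+m\pi,
\]
where $\pi$ is the projection onto $\mu$. On each component of a mode, $P_\infty$ acts as
\[
\partial_\tau^2+(m-1)\partial_\tau-\lambda,\qquad \lambda=\tfrac m{m-1}\lambda_k+m\xi^2-m\pi,\quad\pi\in\{0,1\}.
\]

Let $b'>b\ge(1-m)/2$. We claim that $P_\infty v=h$ can be solved on the conical end with $v=O(\rho^{b'})$ whenever $h=O(\rho^b)$. Choose $b<b_1<b_2<b_3<b'$. If $\lambda\ge\lambda(b_2)$, the operator is invertible on $e^{b_1\tau}L^2(\R)$, because its symbol on that space has real part at most $\lambda(b_1)-\lambda<0$. If $\lambda\le\lambda(b_3)$, both characteristic roots have real part at most $b_3$, and we solve with zero Cauchy data at $t=0$. Join the two solution operators by a smooth partition of unity in $\lambda$. The result has bounded $\xi$-derivatives, uniformly in $k$, which proves the claim.

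Cutting off $mv$ near $t=0$ and subtracting its image under $P$ from $h$ leaves a remainder $O(\rho^{b'-c})$. Start from $b=\beta$ and take $b'-b$ small. After finitely many repetitions we may assume that $|h|_0\le Cf^{(1-m)/2-c'}$ with $c'>0$. Then
\begin{equation}\label{data}
\int_{|s-j|\le1}|h|^2f^{-2}\,d\mathrm{vol}_Y\le C\qquad\text{for all }j.
\end{equation}

\emph{Step 2: harmonics $k\le1$.} For $|\xi|\ge\xi_0$, Lemma \ref{positive}(b) shows that $P$ is invertible on $L^2(f^{-2}W\,dt)$, with inverse of norm $O(\xi^{-2})$. This persists if we insert the weight $e^{\delta\max(-t,0)}$ with $\delta>0$ small. The resolvent identity bounds the $\xi$-derivatives of the inverse.

For $|\xi|\le\xi_1$ we solve with zero Cauchy data at $t_0$. Here $\lambda\le m+m\xi_1^2=2m+1$, so the characteristic roots at $t=+\infty$ have real part at most $\beta_0$. By Gronwall's inequality, the solution and its $\xi$-derivatives are $O(f^\beta)$.

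Joining the two ranges by a partition of unity in $\xi$ gives a solution which is $O(f^\beta)$ on the conical end and decays exponentially on the flat end.

\emph{Step 3: harmonics $k\ge2$.} Write this part of $h$ as $\sum h_j$, with $h_j$ supported in $|s-j|\le1$. Since $|A|^2\le C\sigma^{-2}$, Lemma \ref{positive}(a) makes the second variation coercive for the norm $\int(|\nabla v|^2+|v|^2\sigma^{-2})$. So $Pv_j=h_j$ has a solution of finite norm.

Let $\sigma_0=\max\{a,\sup_{t\ge0}\sigma/f\}$. Put $\sigma_*=\max(\sigma,\sigma_0)$ for $t\le0$ and $\sigma_*=\sigma_0$ for $t\ge0$. The weight $\phi_j=(\sigma_*^2+(s-j)^2)^{3/4}$ satisfies $|\nabla\log\phi_j|^2\le\frac94\sigma^{-2}$, and $\frac94<m+1$. Apply Lemma \ref{positive}(a) to $\phi_jv_j$, first with $\phi_j$ truncated. With \eqref{data}, this gives
\[
\int\phi_j^2|v_j|^2\sigma^{-2}\,d\mathrm{vol}_Y\le C .
\]
As $\sum_j\phi_j^{-1}\le C$, the sum $v=\sum v_j$ is bounded on the conical end and is $O(\sigma)$ on the flat end.

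To improve the latter bound, regard the $\R^{N-n}$ components of $v$ on the flat end as a function on the exterior of a cylinder in $\R^n$. By Lemma \ref{model}(a), its Euclidean Laplacian is $O(e^{-\sigma/4})$. It contains only harmonics of degree at least two. Therefore its $L^2$ norm $\psi(\sigma,s)$ over $\omega\in S^{m-1}$ satisfies, weakly,
\[
\psi_{\sigma\sigma}+\frac{m-1}\sigma\psi_\sigma+\psi_{ss}-\frac{2m}{\sigma^2}\psi\ge-Ce^{-\sigma/4}.
\]
The operator on the left annihilates $\sigma^2$ and $\sigma^{-m}$, and it maps $\sigma^{-m-1}$ to $(m+3)\sigma^{-m-3}$. The maximum principle for bounded functions on the strip $a\le\sigma\le T$ gives
\[
\psi\le C(2\sigma^{-m}-\sigma^{-m-1})+CT^{-1}\sigma^2 .
\]
Let $T\to\infty$. Interior estimates on balls of radius $\sigma/2$ then give $|v|\le C\sigma^{-m}$.
\end{proof}

\section{Gluing twisted tubes}

\begin{theorem}\label{glue}
Let $X\colon M\to\R^N$ be an immersion with $N\ge n+2$, and let $L\subset M$ be a connected domain. Let $U$ be a finite union of disjoint embedded cylinders $\overline{\mathbb B}{}^m\times[-2,2]$, each meeting $L$ in $\overline{\mathbb B}{}^m\times[-1,1]$. Assume that $X$ is minimal near $L\setminus\mathring U$. Let $K\subset L\setminus U$ be compact and let $R'>0$.

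Then there are a set $K'$, obtained from $L$ by removing thin open tubes around finitely many of the segments $\{y\}\times[-1,1]$, and a minimal immersion $X'$ defined near $K'$, with the following properties.
\begin{enumerate}
\item[(a)] Near $K'$, the map $X'$ is regularly homotopic to $X$ through immersions which are as close as desired to $X$ in $C^r(K)$.
\item[(b)] We have $|X'|>R'$ on the walls of the removed tubes.
\item[(c)] We have $|dX'|^2\ge c\,|dX|^2$ on $K'$, where $c>0$ depends only on $n$.
\item[(d)] If $N\ge n+3$, then $|X'|>|X|/\sqrt n-1$ on $K'$.
\end{enumerate}
\end{theorem}

\begin{proof}
Enlarge $L$ by a thin collar to a domain $L^+$ which misses the ends of the cylinders and is such that $X$ is minimal on $L^+\setminus U$. The set $\mathring L^+\setminus U$ is connected because $n\ge3$. By unique continuation, the Dirichlet eigenvalues of $J$ on it are strictly monotone in the width of the collar. We choose the width so that $0$ is not an eigenvalue.

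For small $\eps>0$ put
\[
D=(\log\eps)^2,\qquad d=\eps D,\qquad \ell=\eps D^{m/2+1/4},
\]
so that $\eps\ll d\ll\ell$. Constants below do not depend on $\eps$. Distances in $M$ refer to the metric induced by $X$, and all constructions take place near $L^+$.

\medskip
\emph{Step 1: an approximate solution.} Using a lattice in $\mathbb B^m$ of mesh comparable to $d$, choose segments $\gamma_i=\{y_i\}\times[-2,2]$. We require that their $d$-neighborhoods be disjoint and lie in $U$, and that every point of $U$ be within $C_1d$ of some $\gamma_i$.

Along $\gamma_i$, parametrized by arclength $x$, choose $E(x)\in O(N)$ and Fermi coordinates $(u,x)\in\R^m\times\R$ such that
\[
\partial_xX(0,x)=E(x)(0,1,0),\qquad X(u,x)=X(0,x)+E(x)(u,0,0)+B(u,x),
\]
with $B=O(|u|^2)$. If $N\ge n+3$, we also require that
\begin{equation}\label{frame}
\text{the projection of $X(0,x)$ to the plane $E(x)\C$ have norm less than $1/4$.}
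\end{equation}
To achieve this on one segment, perturb the normal part of $X$ to a nowhere vanishing normal field and take a normal $2$-frame orthogonal to it. Condition \eqref{frame} is open, and the family of all segments is compact. So the frames $E$ can be chosen with uniformly bounded derivatives.

Fix a function $\tilde\sigma(t)$ with $\tilde\sigma'<0$ which equals $\sigma$ for $t\le0$ and $1/\rho$ for large $t$. The formula $(u,x)=(\eps\tilde\sigma\omega,\eps s)$ identifies the $d$-neighborhood of $\gamma_i$, minus $\gamma_i$, with a part of $\mathcal T$. There we define
\begin{equation}\label{approx}
X_\eps=X(0,\eps s)+\eps E(\eps s)\bigl(\sigma\omega,\,0,\,\chi_1\rho e^{is}\bigr)+\chi_2\,B(\eps\sigma\omega,\eps s).
\end{equation}
Here $\chi_1(t)$ equals $1$ for $\tilde\sigma\le D-2$ and $0$ for $\tilde\sigma\ge D-1$, while $\chi_2(t)$ equals $1$ for $t\le0$ and $0$ for $t\ge1$. Elsewhere put $X_\eps=X$.

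Since $E(\eps s)$ varies slowly and $e^{-D/4}=o(\eps)$, the map $X_\eps/\eps$ differs from a rigid motion of $Y$ by $O(\eps D^2f)$, with all derivatives, on each unit ball of $f^{-2}g_Y$. Thus $X_\eps$ is an immersion. Identify the normal bundles of $Y$ and $X_\eps$ by applying $E(\eps s)$ and projecting. The Jacobi operator $J_\eps$ of $X_\eps$ then satisfies
\begin{equation}\label{compare}
\bigl|\eps^2f^2J_\eps v-Pv\bigr|_0\le C\eps D^2|v|_2,\qquad\text{and}\qquad |H(X_\eps)|_0\le CD^2/f .
\end{equation}

Let $r$ be the signed distance to $bU$, negative in $U$, and let $r_+=\max(r,0)$. The \emph{outer part} is the complement of the conical ends. Define a scale $\varsigma$, a weight $w$ for data, and a weight $\tilde w$ for solutions as follows:
\[
\begin{array}{llll}
\text{outer part:}&\varsigma=\eps+r_+,&w=(1+r_+/\ell)^{-4/3},&\tilde w=(1+r_+/\ell)^{2/3},\\[1mm]
\text{conical ends:}&\varsigma=\eps f,&w=f^{\beta-2},&\tilde w=f^{\beta'}.
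\end{array}
\]
The immersion $X_\eps$ has uniformly bounded geometry at scale $\varsigma$. From now on $|v|_j$ is the scale-invariant $C^{j,\alpha}$ norm on balls of radius comparable to $\varsigma$, and $\|h\|=\sup|h|_0/w$.

Fix $\Lambda>R'+\max_{L^+}|X|+1$. Let $\zeta$ be the product of a fixed cutoff in $\mathring L^+$, equal to $1$ near $L$, and a cutoff in $\eps f$, equal to $1$ for $\eps f\le2\Lambda$ and to $0$ for $\eps f\ge3\Lambda$. The mean curvature of $X_\eps$ vanishes on $L^+\setminus U$, and $\beta>1$. Hence \eqref{compare} gives
\begin{equation}\label{error}
\|\zeta H(X_\eps)\|\le CD^2 .
\end{equation}

\medskip
\emph{Step 2: the problem between the tubes.} Let $t_1<0$, and let $\Omega_\eps$ be $\mathring L^+$ with the segments $\gamma_i$ and the sets $\{t\ge t_1\}$ removed. We claim that, for $t_1$ fixed and sufficiently negative and for $\eps$ small, the Dirichlet problem $J_\eps v=h$, $v\in H^1_0(\Omega_\eps)$, is solvable, with
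\begin{equation}\label{outer}
|v|\le C\ell^2\tilde w\,\sup(|h|/w).
\end{equation}

We first construct a barrier on $\Omega_\eps\cap\{r<r_1\}$, where $r_1>0$ is small and fixed. Let $F(r)=\ell^{4/3}(r+3\ell)^{2/3}$ for $r\ge-\ell$. Continue it so that $F\ge\ell^2$, $|F''|\le C$, and $F$ is constant for $r\le-2\ell$. In the metric of $X$ we then have $\Delta F\le-cw$ for $-\ell\le r\le r_1$, and $\Delta F\le C$ for $r\le-\ell$.

Next, let $\eta\ge0$ be a cutoff equal to $1$ on $[0,C_1d]$ and to $0$ beyond $2C_1d$. Define $\phi\le0$, vanishing beyond $2C_1d$, by
\[
\phi'(x)=x^{1-m}\int_x^\infty\eta(y)\,y^{m-1}\,dy .
\]
For $x\ge\eps$ we have
\[
|\phi|\le C\eps^2D^m\log D=o(\ell^2),\qquad |\phi'|\le C\eps D^m,\qquad |\phi''|\le CD^m .
\]
If $r_i$ is the distance to $\gamma_i$, then $\Delta r_i=(m-1)/r_i+O(1)$, and so $\Delta\phi(r_i)=-\eta(r_i)+o(1)$. The supports of these functions have bounded overlap, and $\sum\eta(r_i)\ge1$ on $U$. For a large constant $C_2$, the function $\Phi_0=F+C_2\sum\phi(r_i)$ therefore satisfies
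\[
(\Delta+|A|^2)\Phi_0\le-cw,
\]
after decreasing $r_1$ if necessary.

On a flat end, $X_\eps-X$ is $\eps\,O(e^{-\sigma/2})$ with all derivatives at scale $\eps$. Passing from $X$ to $X_\eps$ thus changes the left side of the last inequality by at most $C\ell^2\eps^{-2}e^{-\sigma/2}$, with $C$ independent of $t_1$. To compensate, subtract $\ell^2e^{-\sigma/4}$ from $\Phi_0$ on each flat end, cut off near $\sigma=D$. For large $\sigma$, this adds at most $-\frac1{20}\ell^2\eps^{-2}e^{-\sigma/4}+o(1)$ to the Laplacian. So, for $t_1$ sufficiently negative, we obtain a function $\Phi$ comparable to $\ell^2\tilde w$ with
\[
(\Delta_\eps+|A_\eps|^2)\Phi\le-cw\qquad\text{on }\Omega_\eps\cap\{r<r_1\}.
\]

Kato's inequality gives $(\Delta_\eps+|A_\eps|^2)|v|\ge-|h|$. Comparison with $\Phi$ yields
\begin{equation}\label{reduce}
\sup\frac{|v|}{\ell^2\tilde w}\le C\sup\frac{|h|}w+C\sup_{r\ge r_1}\frac{|v|}{\ell^2\tilde w}.
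\end{equation}
Suppose that \eqref{outer} fails for a sequence $\eps\to0$. Normalize so that the left side of \eqref{reduce} equals $1$ and $\sup|h|/w\to0$. A subsequence of $\ell^{-4/3}v$ then converges, locally uniformly on $L^+\setminus U$, to a Jacobi field $v_\infty$ of $X$. It vanishes on $bL^+\setminus U$, and it is nonzero by \eqref{reduce}. Moreover $|v_\infty|\le Cr^{2/3}$, so $v_\infty/r\in L^2$. By Caccioppoli's inequality, $v_\infty\in H^1_0(\mathring L^+\setminus U)$, contrary to the choice of $L^+$. This proves \eqref{outer}, and solvability follows from the Fredholm alternative.

\medskip
\emph{Step 3: an approximate right inverse.} Let $h$ be supported in $\operatorname{supp}\zeta$, with $\|h\|\le1$. Let $v_0$ solve the Dirichlet problem of Step 2. By Schauder estimates, $|v_0|_2\le C\ell^2\tilde w$ near $\operatorname{supp}\zeta$ outside the sets $\{t>t_1-1\}$.

Let $\chi$ vanish on these sets and equal $1$ outside the sets $\{t>t_1-2\}$. Then $h-J_\eps(\chi v_0)$ is a sum of terms $h_i$, one for each tube, supported in $\{t\ge t_1-2\}$. Cut off $h_i$ in the variable $x$, outside $\operatorname{supp}\zeta$ and inside $\mathring L^+$. We then have $|\eps^2f^2h_i|_0\le C\ell^2f^\beta$. By Proposition \ref{solver}, there are $v_i$ with $Pv_i=\eps^2f^2h_i$ and
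\[
|v_i|_2\le C\ell^2\sigma^{-m}\quad(t\le0),\qquad|v_i|_2\le C\ell^2f^{\beta'}\quad(t\ge0).
\]
Let $\chi_D(t)$ equal $1$ for $\tilde\sigma\le D/4$ and $0$ for $\tilde\sigma\ge D/2$, with $j$-th derivative $O(D^{-j})$. Define the linear operator
\[
\mathcal Gh=\chi v_0+\sum_i\chi_Dv_i .
\]

On $\operatorname{supp}\zeta$, the difference $J_\eps\mathcal Gh-h$ has two sources. The derivatives of $\chi_D$ contribute at most $C\eps^{-2}\ell^2D^{-m-1}=CD^{-1/2}$, at points where $w=1$. By \eqref{compare}, the difference between $J_\eps$ and the model operator contributes at most $CD^C\eps f^{\beta'-\beta}w$. This is $o(w)$, because $f\le3\Lambda/\eps$ and $\beta'-\beta<1$. Thus, on $\operatorname{supp}\zeta$,
\begin{equation}\label{param}
|\mathcal Gh|_2\le C\ell^2\tilde w\,\|h\|,\qquad\|\zeta(J_\eps\mathcal Gh-h)\|\le o(1)\,\|h\| .
\end{equation}

\medskip
\emph{Step 4: the exact solution.} On $\operatorname{supp}\zeta$ we have
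\begin{equation}\label{small}
\frac{\ell^2\tilde w}{\varsigma}\le CD^C\eps^{2-\beta'},\qquad\frac{\ell^4\tilde w^2}{\varsigma^3w}\le CD^C\eps^{2+\beta-2\beta'}.
\end{equation}
Both exponents of $\eps$ are positive by \eqref{exponents}. When $|v|_2$ and $|\hat v|_2$ are small compared with $\varsigma$, scaling gives
\[
|Q(v)-Q(\hat v)|_0\le C\varsigma^{-3}(|v|_2+|\hat v|_2)\,|v-\hat v|_2 .
\]
By \eqref{error}, \eqref{param} and \eqref{small}, the map
\[
h\longmapsto-\zeta\bigl[H(X_\eps)+(J_\eps\mathcal Gh-h)+Q(\mathcal Gh)\bigr]
\]
is a contraction of a ball $\|h\|\le CD^2$ for small $\eps$. Let $h$ be its fixed point. By \eqref{expand}, $X'=X_\eps+\mathcal Gh$ is a smooth minimal immersion on the interior of $\{\zeta=1\}$. Moreover $|\mathcal Gh|_2=o(\varsigma)$.

Let $K'$ be $L$ with the segments $\gamma_i$ and the sets $\{t>0,\ \eps f>\Lambda\}$ removed. Outside the $d$-neighborhoods of the $\gamma_i$, the map $X'$ is $C^1$-close to $X$, and on $K$ it is $C^r$-close. Push $K'$ radially out of these neighborhoods, interpolate linearly between $X'$ and $X$, and push back. This proves (a). Property (c) follows from \eqref{approx}, since $|\tilde\sigma'|\le C$, $\tilde\sigma\le C\sigma$ and $f\ge1$.

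On a conical end, put $\lambda=\eps\rho$. By \eqref{approx} and Lemma \ref{model}(b),
\[
X'=X(0,x)+\lambda E(x)\bigl(\sqrt{m-1}\,\omega,\,0,\,e^{is}\bigr)+o(1).
\]
This gives (b), by the choice of $\Lambda$. If $p$ is orthogonal to $E(x)\C$, then
\[
\bigl|p+\lambda E(x)(\sqrt{m-1}\,\omega,0,e^{is})\bigr|^2\ge\bigl(|p|-\sqrt{m-1}\,\lambda\bigr)^2+\lambda^2\ge|p|^2/m .
\]
By \eqref{frame}, such a point $p$ lies within $1/4$ of $X(0,x)$. On the outer part $X'=X+o(1)$. This proves (d).
\end{proof}

\section{A general position theorem}

The following is the analogue of \cite[Theorem 1.4]{AFL2}, and its proof follows the same transversality scheme.

\begin{theorem}\label{generic}
Let $N\ge2n+1$, and let $X\colon M\to\R^N$ be an immersion which is minimal near a connected domain $L$. Then $X$ can be approximated in $C^r(M)$ by immersions which are minimal near $L$, injective on $L$, and equal to $X$ outside a compact set.
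\end{theorem}

\begin{proof}
Let $M'$ be a connected open neighborhood of $L$ on which $X$ is minimal. Minimal submanifolds are real analytic \cite{Mo}, so local Jacobi fields with a prescribed value at a point exist by the Cauchy--Kovalevskaya theorem. The Lax--Malgrange theorem \cite{La,Ma} states that, for an elliptic operator whose adjoint has the unique continuation property, solutions near a compact Runge set are approximable by global solutions. Hence Jacobi fields on $M'$ take arbitrary normal values at any two distinct points.

The set $Z=\{(p,q)\in L\times L:p\ne q,\ X(p)=X(q)\}$ is compact. So there is a finite dimensional space $\mathcal V$ of Jacobi fields such that $\{v(p)-v(q):v\in\mathcal V\}$ contains the normal space at $p$ for every $(p,q)\in Z$.

Take $L\subset\Omega\Subset M'$, a cutoff $\zeta\in C_c^\infty(\Omega)$ equal to $1$ near $L$, and $G$ from Lemma \ref{inverse}. For small $v\in\mathcal V$, the implicit function theorem solves $h=-\zeta Q(v+Gh)$ with $h=O(|v|^2)$. The immersions $X_v=X+\zeta(v+Gh)$ are minimal near $L$.

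The map $(v,p,q)\mapsto X_v(p)-X_v(q)$ is a submersion near $\{0\}\times Z$. Its zero set there has dimension $\dim\mathcal V+2n-N<\dim\mathcal V$, so it projects to a null set in $\mathcal V$. For small $v$, all double points of $X_v|_L$ lie near $Z$. Thus $X_v|_L$ is injective for almost every small $v$.
\end{proof}

\section{Proper and complete minimal submanifolds}

\begin{lemma}\label{step}
Let $K\subset\mathring L$ be Runge domains in $M$, with $K$ nonempty and $L$ connected. Let $X\colon M\to\R^N$, $N\ge n+2$, be an immersion which is minimal near $K$. Then $X$ is regularly homotopic, through immersions as close as desired to $X$ in $C^r(K)$, to an immersion $X'$ which is minimal near $L$. Moreover, $X'$ can be chosen as follows.
\begin{enumerate}
\item[(a)] If $N\ge n+3$, $|X|>R$ on $M\setminus\mathring K$, and $R'>\max(R,0)$, then $|X'|>R/\sqrt n-1$ on $M\setminus K$ and $|X'|>R'$ on $M\setminus\mathring L$.
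\item[(b)] If $N=n+2$, then every path from $K$ to $bL$ has $X'$-length greater than $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The complement of a ball in $\R^N$ is $n$-connected. By (SH2) we may therefore modify $X$ away from $K$ so that $|X|>R''$ on $M\setminus\mathring L$, where $R''$ is as large as we wish. In case (a) we keep $|X|>R$ on $M\setminus\mathring K$ and take $R''/\sqrt n-1>R'$.

Triangulate $L\setminus\mathring K$ smoothly and apply Lemma \ref{thin} to the $(n-1)$-skeleton. Now $X$ is minimal near $L$, except in finitely many disjoint closed balls contained in $\mathring L\setminus K$.

Since $K$ is Runge, each component of $L\setminus K$ meets $bL$. It therefore contains an arc with both endpoints on $bL$. Extend this arc slightly and thicken it to a cylinder. A diffeomorphism with compact support in the interior of the component moves its balls into this cylinder. The preimages of the cylinders form a set $U$ as in Theorem \ref{glue}.

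That theorem gives a minimal immersion $X_1$ near a set $K'=L\setminus(\text{tubes})$. In case (a), its properties (b) and (d) give $|X_1|>R'$ on $bK'$ and $|X_1|>R/\sqrt n-1$ on $K'\setminus\mathring K$. In case (b), take $R'$ and $R''$ large. Its properties (b) and (c) then show that every path from $K$ to $bK'$ has length greater than $1$.

By (SH1), $X_1$ extends to an immersion of $M$ which is regularly homotopic to $X$. In case (a), (SH2) lets us arrange that $|X_1|>R'$ on $M\setminus\mathring K'$.

It remains to restore the topology of $L$. In each removed tube choose one cross-section, which is an $(n-1)$-disc. By Lemma \ref{thin}, a $C^1$-small perturbation $X_2$ of $X_1$ is minimal near the union of $K'$ and these discs. The complement of this union in $L$ consists of half-balls attached to $bL$. Hence there is a diffeomorphism $\Psi$, isotopic to the identity by an isotopy supported away from $K$, which maps $L$ onto a thin neighborhood of the union. Then $X'=X_2\circ\Psi$ has the required properties.
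\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $K$ is empty, first use Lemma \ref{thin} to make $X$ minimal near a point, and let $K$ be that point. Enlarge $K$ to a Runge domain $K_0$ near which $X$ is minimal. Choose an exhaustion $K_0\Subset K_1\Subset\cdots$ of $M$ by Runge domains, with $K_j$ connected for $j\ge1$. Put $X_0=X$, $R_0=-1$, and $R_j=j$ for $j\ge1$.

Lemma \ref{step} gives inductively immersions $X_j\colon M\to\R^N$ which are minimal near $K_j$. It also gives regular homotopies from $X_j$ to $X_{j+1}$ which stay within $\eta_j$ of $X_j$ in $C^{r+j+2}(K_j)$, where $\eta_j>0$ may be chosen after $X_j$. If $N\ge n+3$, we have
\[
|X_j|>R_j\ \text{ on }M\setminus\mathring K_j,\qquad|X_{j+1}|>R_j/\sqrt n-1\ \text{ on }M\setminus K_j .
\]
If $N\ge2n+1$, Theorem \ref{generic} lets us make $X_j$ injective on $K_j$ for $j\ge1$. If $N=n+2$, every path from $K_j$ to $bK_{j+1}$ has $X_{j+1}$-length greater than $1$.

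Choose the $\eta_j$ to decrease fast enough. Then $X_j$ converges smoothly on compact sets to a minimal immersion $\widetilde X$ which is close to $X$ on $K$, and which is injective if $N\ge2n+1$. The concatenated homotopies form a regular homotopy from $X$ to $\widetilde X$.

If $N\ge n+3$, then $|\widetilde X|>R_j/\sqrt n-2$ on $K_{j+1}\setminus K_j$, so $\widetilde X$ is proper. If $N=n+2$, a divergent path has length at least $1/2$ in each of infinitely many of the sets $K_{j+1}\setminus K_j$, so $\widetilde X$ is complete.
\end{proof}

\end{document}
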